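\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Spanning trees and determinants of surfaces]{Spanning trees of random Delaunay graphs and the determinant of a Riemannian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Delaunay graph of a Poisson set of points on a closed Riemannian surface is considered as a graph without weights. Its Laplacian is proved to recover the eigenvalues and eigenfunctions of the Laplace--Beltrami operator and, in the mean, the zeta-function beyond its half-plane of convergence. In particular, the expected logarithm of the number of spanning trees has an asymptotic expansion whose constant term gives the zeta-regularized determinant. This establishes the Cardy--Peschel logarithm and Polyakov's formula for a purely combinatorial model on an arbitrary closed surface.
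\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X$ be a finite set of points on a smooth closed connected Riemannian surface $M$. The Voronoi cell of $x\in X$ is $C_x=\{z\in M: d(z,x)=d(z,X)\}$. Two distinct points are neighbours, $x\sim y$, if their cells intersect. This defines a connected graph, the Delaunay graph of $X$. We take for $X$ a Poisson process with $n$ points per unit area and study the finite-dimensional operator
$$
Du(x)=n\sum_{y\sim x}\bigl(u(x)-u(y)\bigr).
$$
The edges carry no weights, so the metric is forgotten once the graph is drawn. We show that, as $n\to\infty$, the graph nevertheless determines

1) the eigenvalues and eigenfunctions of the Laplace--Beltrami operator $\Delta$;

2) in the mean, the zeta-function of $\Delta$ in a strip where its series diverges, and the regularized determinant of $\Delta$.

Pesenson \cite{Pe} attached to a finite subset of a compact $d$-dimensional manifold an operator in a space of polyharmonic splines. He proved that its eigenvalues converge to those of $\Delta$ and that its zeta-function converges for $\re s>d/2$. For Whitney forms such results go back to Dodziuk \cite{Do}. This half-plane stops short of the point $s=0$, where the determinant is defined, and it is a long-standing problem to recover the determinant from a discretization (see \cite{Ve}).

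For surfaces, Cardy and Peschel \cite{CP} predicted that the free energy of a critical lattice model contains a universal logarithmic term proportional to the Euler characteristic. Expansions of this kind have been proved for periodic lattices on flat tori \cite{DD,CJK}, on polygons \cite{Ke,Gr}, and on flat surfaces with conical points \cite{Fi,IK}. Sridhar \cite{Sr} allowed smoothly varying weights on a square lattice, and M\"uller \cite{Mu} treated the combination of determinants that defines the torsion. Izyurov and Khristoforov \cite[Section 1]{IK} describe the obstacle on a curved surface. It carries no lattice that looks the same everywhere, while the leading term, of order $n$, depends on the lattice and has to be known up to $o(1)$. We overcome this obstacle with the random lattice of Christ, Friedberg and Lee \cite{CFL}, used without weights.

Let $V$, $\chi$ and $K$ be the area, the Euler characteristic and the Gauss curvature of $M$. Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $\Delta$ and $\varphi_j$ real orthonormal eigenfunctions. The function $\zeta(s)=\sum_{j\ge1}\lambda_j^{-s}$ continues meromorphically, $\zeta(0)=\chi/6-1$, and by definition $\det\Delta=e^{-\zeta'(0)}$. Put $N=|X|$, and let $\tau$ be the number of spanning trees of the Delaunay graph ($\tau=1$ if $N\le1$). Our main result is the following.

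\begin{thm}\label{main}
There are absolute constants $a,b\in\mathbb R$ and $\sigma,\delta>0$ such that for every closed connected Riemannian surface, as $n\to\infty$,
\begin{equation}\label{trees}
\E\log\tau=a\,nV-\frac{\chi}{6}\log n+b\chi+\log\frac{\det\Delta}{\sigma V}+O(n^{-\delta}).
\end{equation}
\end{thm}

We do not evaluate $a$, $b$ or $\sigma$. They cancel when two metrics of the same area on the same surface are compared. Osgood, Phillips and Sarnak \cite{OPS} showed, using Polyakov's formula, that in a conformal class with fixed area $\det\Delta$ is maximal exactly at the metrics of constant curvature. Theorem \ref{main} turns both facts into statements about counting trees.

\begin{cor}
Let $g_0$ and $g=e^{2\gamma}g_0$ be metrics of equal area on a closed orientable surface. Then
$$
\lim_{n\to\infty}\bigl(\E_g\log\tau-\E_{g_0}\log\tau\bigr)
=-\frac1{12\pi}\int_M\bigl(|\nabla_0\gamma|^2+2K_0\gamma\bigr)\,dA_0 .
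$$
If $g_0$ has constant curvature and $g$ does not, then $\E_g\log\tau<\E_{g_0}\log\tau$ for all large $n$.
\end{cor}

The constant $\sigma$ is the effective conductivity of the graph. Denote the eigenvalues of $D$ by $0=\mu_0<\mu_1\le\dots\le\mu_{N-1}$. For functions on $X$ we use the notation
$$
\langle u,v\rangle=\frac1n\sum_{x\in X}u(x)v(x),\qquad
\En(u,v)=\langle Du,v\rangle=\sum_{\text{edges }xy}(u(x)-u(y))(v(x)-v(y)),
$$
$\|u\|^2=\langle u,u\rangle$ and $\En(u)=\En(u,u)$. Functions on $M$ are restricted to $X$ without change of notation.

\begin{thm}\label{eig}
There is an absolute $\delta_0>0$ such that, with probability $1-O(n^{-\delta_0})$,
$$
|\mu_j-\sigma\lambda_j|\le n^{-\delta_0}\qquad\text{for all }j\le n^{\delta_0}.
$$
For fixed $j$, with the same probability, every unit eigenvector belonging to $\mu_j$ differs by $O(n^{-\delta_0})$, uniformly on $X$, from an eigenfunction belonging to $\lambda_j$.
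\end{thm}

In Euclidean space, an invariance principle for this graph, without a rate, was proved by Rousselle \cite{Ro}. For random geometric graphs in Euclidean domains, optimal spectral rates are due to Armstrong and Venkatraman \cite{AV}.

Put $\zeta_X(s)=\sum_{j\ge1}\mu_j^{-s}$. The next theorem is the counterpart for curved surfaces of a formula of Friedli and Karlsson \cite{FK} for discrete tori.

\begin{thm}\label{zeta}
There is a function $A(s)$, independent of $M$, such that for $0<\re s\le1$, $s\ne1$,
$$
\lim_{n\to\infty}\bigl(\E\zeta_X(s)-A(s)Vn^{1-s}\bigr)=\sigma^{-s}\zeta(s).
$$
\end{thm}

These results follow from two theorems on the resolvent. For $t>0$ set
$$
R=(1+tD)^{-1},\qquad h=n^{-1/2}\log n,\qquad \ell=\max(\sqrt t,h).
$$
The matrix $R$ has nonnegative entries and $R1=1$, so $\|Rf\|_\infty\le\|f\|_\infty$. The following Approximation Theorem controls the large scales.

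\begin{thm}\label{approx}
There are an absolute $\kappa_0\in(0,1/100]$ and numbers $\sigma_n$, independent of $M$, with the following property. Let $t=n^{-\kappa_0}$. Then $|\sigma_n|\le1/t$ for large $n$, and for each $f\in C^3(M)$, with probability at least $1-C(M)t$,
$$
\max_X\bigl|t^{-1}(f-Rf)-\sigma_n\Delta f\bigr|\le C(M)\,t^{2/5}\|f\|_{C^3}.
$$
\end{thm}

The second theorem says that all small scales, including the scale of a single edge, contribute only multiples of $V$ and $\chi$.

\begin{thm}\label{trace}
Fix $\kappa>0$. There are numbers $p_{n,t},q_{n,t}$, independent of $M$, such that uniformly for $0<t\le n^{-\kappa}$
$$
\E\Tr R^2=p_{n,t}V+q_{n,t}\chi+O(\ell^{1/2}).
$$
\end{thm}

Throughout, $n$ is large and constants may depend on $M$ and $\kappa$ unless they are called absolute. We write $F\preceq G$ for $F\le C(\log n)^CG$. A quantity is \emph{negligible} if it is $O(n^{-m})$ for every $m$.

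\begin{defn}
A finite set is \emph{admissible} if every open ball of radius $h/10$ contains at least $3$ and at most $\log^3n$ of its points.
\end{defn}

Since $nh^2=\log^2n$, Poisson tail bounds show that $X$ fails to be admissible with negligible probability. That event contributes negligibly to the mean of any quantity bounded by a fixed power of $n+N$, and we shall discard it without further comment. For an admissible set $C_x\subset B(x,h/10)$, all edges are shorter than $h/5$, and all degrees are $\preceq1$. Adding a point $z$ to an admissible set affects only cells and edges inside $B(z,h)$.

We need two estimates for functions on $X$. The first is a Poincar\'e type inequality.

\begin{lem}\label{poinc}
Let $X$ be admissible, or an admissible set with one point added. There is a linear map $u\mapsto\tilde u$ into the Lipschitz functions on $M$ such that
\begin{equation}\label{P1}
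\sum_{d(x,y)\le10h}|u(x)-u(y)|^2+\sum_{x}\sup_{B(x,h)}|\tilde u-u(x)|^2+\int_M|\nabla\tilde u|^2\preceq\En(u).
\end{equation}
Moreover, for $t\le V$,
\begin{equation}\label{P2}
(\osc_Xu)^2\preceq\En(u),\qquad \mu_j\succeq j/V,\qquad (R^2)_{xx}\preceq\frac1{n\ell^2}.
\end{equation}
\end{lem}

\begin{lem}\label{holder}
There is an absolute $\alpha\in(0,1]$ such that, with probability $1-O(n^{-1/3})$, the following holds for $X$ and for every set obtained from $X$ by adding one point. For all $u$, all $z\in M$ and all $\rho\ge n^{-1/8}$,
$$
\osc_{B(z,\rho)}u\preceq\rho^\alpha\bigl(\|u\|_\infty+\|Du\|_\infty\bigr).
$$
\end{lem}

Several ideas in the proofs have predecessors. In isothermal coordinates curvature amounts, up to rare defects, to a change of the intensity of the Poisson process; this was observed by Benjamini and Schramm \cite{BS}. Our central step, Lemma \ref{smooth}, shows that averages of the resolvent depend smoothly on the intensity, although the laws involved are almost mutually singular. Its proof uses a tensor product representation in the spirit of Mookerjee's augmented space \cite{Mo}; a related regularity theorem for homogenized coefficients is in \cite{DG}. Variance inequalities were brought into homogenization by Naddaf and Spencer and by Gloria and Otto (see \cite{GO}). Lemma \ref{holder} uses the classical length--area and hole-filling arguments; compare \cite{GMS}. The splitting of the Mellin transform in Section 3 follows \cite{CJK,IK}.

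\section{Proof of Theorem \ref{eig}}

Let $cM$ denote $M$ with its metric tensor multiplied by $c$. A Poisson process of intensity $n$ on $cM$ is a process of intensity $cn$ on $M$, with the same graph. Thus the operators $D$ and $\Delta$ of the pair $(cM,n)$ are those of $(M,cn)$ divided by $c$. We use this together with the following remark.

\begin{lem}\label{scal}
Let $\beta>0$. If $y(cn)=y(n)+O(n^{-\beta})$ for each fixed $c>1$, then $y(n)=y_\infty+O(n^{-\beta})$ for a constant $y_\infty$.
\end{lem}

\begin{proof}
The case $c=2$ shows that $y_\infty(n)=\lim_jy(2^jn)$ exists and equals $y(n)+O(n^{-\beta})$. The general case gives $y_\infty(cn)=y_\infty(n)$.
\end{proof}

Take $t=n^{-\kappa_0}$ and put
$$
\omega=t^{-1/20},\qquad T=t^{-1}(1-R)=D(1+tD)^{-1}.
$$
There are $O(\omega)$ eigenvalues $\lambda_j\le\omega$. For these, Sobolev embedding gives $\|\varphi_j\|_\infty\le C\omega$ and $\|\varphi_j\|_{C^3}\le C\omega^3$. The variable $\langle\varphi_i,\varphi_j\rangle$ has mean $\delta_{ij}$ and variance $O(\omega^4/n)$. By Chebyshev's inequality and Theorem \ref{approx}, with probability $1-O(t^{1/2})$,
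\begin{equation}\label{quasi}
|\langle\varphi_i,\varphi_j\rangle-\delta_{ij}|\le t^3,\qquad
\|T\varphi_j-\sigma_n\lambda_j\varphi_j\|\le Ct^{1/4}\qquad(\lambda_i,\lambda_j\le\omega).
\end{equation}
We may also assume the conclusions of Lemmas \ref{poinc} and \ref{holder}.

Let $E$ be the span of the restrictions of these $\varphi_j$ to $X$, and $P$ the orthogonal projection onto $E^\perp$. Orthonormalize the restrictions by the inverse square root of their Gram matrix, which is $1+O(t^2)$ in norm. We have $\|T\|\le1/t$, $|\sigma_n|\le 1/t$ and $t^{1/4}\omega^{1/2}\le t^{1/5}$. Since $T$ is symmetric, \eqref{quasi} gives, in operator norm,
\begin{equation}\label{block}
T=T_0\oplus PTP+O(t^{1/5}),
\end{equation}
where $T_0$ is diagonal in the new basis of $E$, with entries $\sigma_n\lambda_j$.

We bound the second block from below. Given $u$, let $w$ be the $L_2(M)$-projection of $\tilde u$ onto the span of the $\varphi_j$ with $\lambda_j\le\omega$. Then
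$$
\int_M|\tilde u-w|^2\le\omega^{-1}\int_M|\nabla\tilde u|^2,\qquad
\sup_M|\nabla w|^2\le C\omega^2\int_M|\nabla\tilde u|^2 .
$$
Average the identity $u(x)-w(x)=(u(x)-\tilde u)+(\tilde u-w)+(w-w(x))$ over $B(x,h)$. By \eqref{P1},
$$
\|Pu\|^2\le\|u-w\|^2\preceq(h^2+\omega^{-1}+h^2\omega^2)\En(u)\preceq\omega^{-1}\En(u).
$$
We apply this to the spectral component of $u$ on which $D\le1/t$, where $D\le2T$. On the other component $1\le2tT$. Hence $\|Pu\|^2\preceq\omega^{-1}\langle Tu,u\rangle$ for all $u$, and the eigenvalues of $PTP$ on $E^\perp$ are $\succeq\omega$.

Next, $\sigma_n\lambda_1=\langle T\varphi_1,\varphi_1\rangle+O(t^{1/5})$. The inner product is at most $\En(\varphi_1)\preceq1$. It is $\succeq1$, because $\mu_1\succeq1$ and $\varphi_1$ is almost orthogonal to the constants. Thus $1\preceq\sigma_n\preceq1$.

For $j\le\omega^{1/2}$ the number $\sigma_n\lambda_j\preceq\omega^{1/2}$ therefore lies below the spectrum of the second block. The min-max principle and \eqref{block} give $\mu_j/(1+t\mu_j)=\sigma_n\lambda_j+O(t^{1/5})$, and so
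\begin{equation}\label{mu}
\mu_j=\sigma_n\lambda_j+O(t^{1/5}),\qquad j\le\omega^{1/2}.
\end{equation}
Comparing \eqref{mu} with $j=1$ for $(cM,n)$ and $(M,cn)$, we get $\sigma_{cn}=\sigma_n+O(n^{-\kappa_0/5})$. By Lemma \ref{scal}, $\sigma_n=\sigma+O(t^{1/5})$, and $\sigma>0$ because $\sigma_n\succeq1$. Hence $|\mu_j-\sigma\lambda_j|\le Ct^{1/5}\omega^{1/2}=Ct^{7/40}$ for $j\le\omega^{1/2}$.

Finally, fix $j$ and a unit eigenvector $u$ for $\mu_j$. By \eqref{block}, $\|u-\varphi\|=O(t^{1/5})$ for an eigenfunction $\varphi$ of bounded norm belonging to $\lambda_j$. By \eqref{P2}, $\|u\|_\infty+\|Du\|_\infty\preceq1$. A ball of radius $\rho=t^{1/10}$ contains $\succeq n\rho^2$ points, so Lemma \ref{holder} gives $\|u-\varphi\|_\infty\preceq\rho^\alpha+t^{1/5}/\rho$. Theorem \ref{eig} follows with a small $\delta_0$.

\section{Approximation of the zeta-function and of the determinant}

Let $M_1$ be a flat torus and $M_2$ a round sphere, both of area $1$. For a quantity $F$ depending on a surface put
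$$
F^\sharp(M)=F(M)-F(M_1)V-\tfrac12\bigl(F(M_2)-F(M_1)\bigr)\chi .
$$
This operation is linear and annihilates $V$ and $\chi$. Since the graph is simple and connected, $n/N^2\le\mu_j\le nN$ for $j\ge1$. Hence $\E\zeta_X$ is an entire function. Put
$$
Z(s)=\E\zeta_X(s)-\sigma^{-s}\zeta(s).
$$

\begin{lem}\label{cont}
There is an absolute $\delta\in(0,1)$ such that $Z^\sharp$ is holomorphic and $O(n^{-\delta})$ on each compact subset of the strip $-1/60\le\re s\le1$.
\end{lem}

\begin{proof}
Set
$$
G(t)=\E\sum_{j\ge1}(1+t\mu_j)^{-2}-\sum_{j\ge1}(1+t\sigma\lambda_j)^{-2}
=\E\Tr R^2+e^{-nV}-\Tr(1+t\sigma\Delta)^{-2}.
$$
For $1<\re s<2$,
\begin{equation}\label{mellin}
\Gamma(s)\Gamma(2-s)Z(s)=\int_0^\infty t^{s-1}G(t)\,dt.
\end{equation}

We claim that for all $t>0$
\begin{equation}\label{large}
|G(t)|\le Cn^{-\delta_0/2}t^{-2}.
\end{equation}
The derivative of $(1+t\mu)^{-2}$ in $\mu$ is at most $2t^{-2}\mu^{-3}$ in absolute value. So on the event of Theorem \ref{eig} the indices $j\le n^{\delta_0}$ contribute $O(n^{-\delta_0}t^{-2})$. Since $\mu_j\succeq j$ and $\lambda_j\ge cj$, the other indices and the complementary event contribute $\preceq n^{-\delta_0}t^{-2}$. This proves \eqref{large}.

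Now let $\kappa=\delta_0/10$, $t_0=n^{-\kappa}$ and $\varepsilon_n=(e^{-nV})^\sharp$. We claim that
\begin{equation}\label{small}
G^\sharp(t)=\varepsilon_n+O(t^{1/30}),\qquad 0<t\le t_0.
\end{equation}
The heat expansion $\Tr e^{-t\Delta}=V/(4\pi t)+\chi/6+O(t)$ of \cite{MS}, together with $(1+y)^{-2}=\int_0^\infty ve^{-v}e^{-vy}dv$, gives
$$
\Tr(1+t\sigma\Delta)^{-2}=\frac V{4\pi\sigma t}+\frac\chi6+O(t).
$$
For $t\le n^{-6}$ we have $\E\Tr R^2=nV+O(n^3t)=nV+O(t^{1/2})$. For $n^{-6}\le t\le t_0$ we use Theorem \ref{trace} and $\ell^{1/2}\le Ct^{1/30}$. This proves \eqref{small}.

By \eqref{mellin},
$$
\Gamma(s)\Gamma(2-s)Z^\sharp(s)=\frac{\varepsilon_nt_0^s}{s}
+\int_0^{t_0}t^{s-1}\bigl(G^\sharp(t)-\varepsilon_n\bigr)dt+\int_{t_0}^\infty t^{s-1}G^\sharp(t)\,dt.
$$
Both integrals are holomorphic for $-1/30<\re s<2$, so the identity extends to this strip. For $-1/60\le\re s\le1$ they are $O(n^{-\kappa/60})$ and $O(n^{-\delta_0/2+3\kappa})$ respectively. It remains to note that $\varepsilon_n$ is negligible and that $1/(s\Gamma(s)\Gamma(2-s))$ is entire.
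\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Cauchy's estimate at $s=0$, the quantity
$$
-Z'(0)=\E\sum_{j\ge1}\log\mu_j-(\chi/6-1)\log\sigma-\log\det\Delta
$$
is, up to $O(n^{-\delta})$, a linear combination of $V$ and $\chi$ with coefficients depending only on $n$. Kirchhoff's theorem gives $\prod_{j\ge1}\mu_j=n^{N-1}N\tau$ for $N\ge1$. Since $N$ is Poisson with mean $nV$,
$$
\E\sum_{j\ge1}\log\mu_j=\E\log\tau+Vn\log n+\log V+O(1/n).
$$
Consequently there are $a_n,b_n$, independent of $M$, with
$$
W(M,n):=\E\log\tau+\frac\chi6\log n-\log\frac{\det\Delta}{\sigma V}=a_nV+b_n\chi+O(n^{-\delta}).
$$
Passing from $M$ to $cM$ multiplies $(\det\Delta)/V$ by $c^{-\zeta(0)-1}=c^{-\chi/6}$. Hence $W(cM,n)=W(M,cn)$. Taking $M=M_1$ and $M=M_2$, we obtain
$$
a_{cn}=ca_n+O(n^{-\delta}),\qquad b_{cn}=b_n+O(n^{-\delta}).
$$
Lemma \ref{scal}, applied to $a_n/n$ with $\beta=1+\delta$ and to $b_n$ with $\beta=\delta$, gives $a_n=an+O(n^{-\delta})$ and $b_n=b+O(n^{-\delta})$. This is \eqref{trees}.
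\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
Fix $s$. By Lemma \ref{cont}, $Z(s)=A_nV+B_n\chi+O(n^{-\delta})$, where $A_n,B_n$ are determined by $M_1,M_2$ and are locally bounded in $n$. The value of $Z(s)$ for $(cM,n)$ is $c^s$ times its value for $(M,cn)$. Therefore
$$
A_{cn}=c^{1-s}A_n+O(n^{-\delta}),\qquad B_{2n}=2^{-s}B_n+O(n^{-\delta}).
$$
Lemma \ref{scal}, applied to $n^{s-1}A_n$, gives $A_n=A(s)n^{1-s}+O(n^{-\delta})$. Since $|2^{-s}|<1$, we also have $B_n\to0$.
\end{proof}

\section{A Poincar\'e type inequality and local analysis of Delaunay graphs}

\begin{proof}[Proof of Lemma \ref{poinc}]
If $d(x,y)\le10h$, the points whose cells meet the geodesic from $x$ to $y$ span a connected subgraph. So $x$ and $y$ are joined by a path of $\preceq1$ edges in $B(x,11h)$. Each edge is used by $\preceq1$ pairs, and the Cauchy--Schwarz inequality bounds the first term of \eqref{P1}. Put
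$$
\tilde u(z)=\sum_xu(x)(h-d(x,z))_+\Big/\sum_x(h-d(x,z))_+ .
$$
This is an average of the values of $u$ in $B(z,h)$, and $|\nabla\tilde u(z)|\preceq h^{-1}\osc_{B(z,h)}u$ almost everywhere. So the other two terms are $\preceq$ the first.

By the Poincar\'e inequality in dimension two, the averages of $\tilde u$ over $B(x,2^ih)$ and $B(x,2^{i+1}h)$ differ by at most $C(\int|\nabla\tilde u|^2)^{1/2}$. After $O(\log n)$ steps the ball is the whole surface. This gives the first bound in \eqref{P2}.

If $\tilde u$ is orthogonal to $\varphi_0,\dots,\varphi_{j-1}$, then by \eqref{P1}
$$
\|u\|^2\preceq h^2\En(u)+\int_M\tilde u^2\preceq(h^2+\lambda_j^{-1})\En(u).
$$
Since $\lambda_j\ge cj/V$ and $j<N\preceq V/h^2$, the min-max principle gives the second bound.

Finally, the first bound implies $u(x)^2\preceq\En(u)+\|u\|^2/V\le t^{-1}(\|u\|^2+t\En(u))$. Hence
$$
(R^2)_{xx}\le R_{xx}=\sup_u\frac{u(x)^2}{n(\|u\|^2+t\En(u))}\preceq\min\Bigl(1,\frac1{nt}\Bigr)\preceq\frac1{n\ell^2}.\qedhere
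$$
\end{proof}

The same proof applies, with uniform constants, to flat square tori of side between $h$ and $1$.

We shall use the Mecke formula and the variance inequality for square integrable functions of a Poisson process \cite[Chapters 4 and 18]{LP}:
\begin{equation}\label{var}
\Var\Phi(X)\le n\int_M\E\bigl(\Phi(X\cup\{z\})-\Phi(X)\bigr)^2dz.
\end{equation}

\begin{proof}[Proof of Lemma \ref{holder}]
For an edge $e=xy$ let $L_e=\max\{d(c,x):c\in C_x\cap C_y\}$, so that $d(x,y)\le2L_e$. We first show that, with probability $1-O(n^{-1/3})$,
\begin{equation}\label{reg}
\sum_{e\subset B(z,\rho)}L_e^2\le C_0\rho^2\qquad(z\in M,\ n^{-1/8}\le\rho\le\rho_M),
\end{equation}
where $C_0$ is absolute and $\rho_M>0$ is small. Here $e\subset B$ means that both ends lie in $B$.

Suppose that $x\sim y$ in $X\cup\{x,y\}$ and $v\le L_{xy}\le h$. Then there is an empty open ball of radius $v'=\max(v,d(x,y)/2)$ with $x$ on its boundary. It contains one of a bounded number of fixed balls of radius $v'/4$. So this event has probability at most $C\exp(-cn(v^2+d(x,y)^2))$, with absolute constants. Integrating in $v$ and using the Mecke formula, we bound the mean of the sum in \eqref{reg}, up to a negligible term, by
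$$
Cn^2\int_{B(z,\rho)}\int_{B(x,2h)}n^{-1}e^{-cn\,d(x,y)^2}dy\,dx\le C\rho^2 .
$$
Adding a point to an admissible set changes the sum by $\preceq h^2$, and not at all if the point is outside $B(z,2\rho)$. By \eqref{var} the variance is $\preceq\rho^2/n$. So the sum exceeds its mean by $\rho^2$ with probability $\preceq1/(n\rho^2)$. Use dyadic radii and a net of $O(\rho^{-2})$ centres for each radius. Then \eqref{reg} fails with probability $\preceq n^{-1/2}$. After increasing $C_0$ by $1$, it survives the addition of a point.

Assume \eqref{reg}. We may suppose that $\rho_1=\sqrt\rho$ is smaller than $\rho_M$ and than $1/100$, since otherwise the claim is trivial. Let $v$ equal $u$ outside $B(z,\rho_1)$ and satisfy $Dv=0$ inside. For $w=u-v$, \eqref{P2} gives
$$
\|w\|_\infty^2\preceq\En(w)=\langle Du,w\rangle\preceq\rho_1^2\|Du\|_\infty\|w\|_\infty .
$$
Thus $\|w\|_\infty\preceq\rho\|Du\|_\infty$, and it remains to treat $v$.

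Let $\Omega(q)$ be the oscillation of $v$ on $B(z,q)$ and $\En_q$ the part of $\En(v)$ carried by the edges in this ball. For $\rho\le q\le\rho_1/4$ we claim that, with an absolute $C$,
\begin{equation}\label{hole}
\En_q\le C\,\Omega(3q)^2,\qquad \Omega(q)^2\le C(\En_{4q}-\En_q).
\end{equation}
Let $\eta$ be $q^{-1}$-Lipschitz, equal to $1$ on $B(z,q)$ and to $0$ outside $B(z,2q)$. Subtract a constant so that $|v|\le\Omega(3q)$ on $B(z,3q)$. Since $\En(v,\eta^2v)=0$,
$$
\En_q\le\En(\eta v)=\sum_{\text{edges }xy}v(x)v(y)(\eta(x)-\eta(y))^2 .
$$
Now \eqref{reg} gives the first inequality.

For $q'\in[2q,3q]$ let $\Sigma$ be the set of points whose cells meet the circle $\partial B(z,q')$. Cells are connected, so $\Sigma$ separates the points whose cells lie inside the circle from those whose cells lie outside. By the maximum principle, $\Omega(q)\le\osc_\Sigma v$. The edges $xy$ for which $C_x\cap C_y$ meets the circle make $\Sigma$ a connected graph. Hence $\Omega(q)$ is at most the sum of $|v(x)-v(y)|$ over these edges. An edge $e$ occurs for a set of $q'$ of length at most $2L_e$. Integration in $q'$ gives
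$$
q\,\Omega(q)\le2\sum_{e=xy\subset B(z,4q)\setminus B(z,q)}L_e|v(x)-v(y)|.
$$
The Cauchy--Schwarz inequality and \eqref{reg} give the second inequality in \eqref{hole}.

Combining the two inequalities, we get $\En_q\le C(\En_{12q}-\En_q)$ for $\rho\le q\le\rho_1/12$. That is, $\En_q\le\vartheta\En_{12q}$ with an absolute $\vartheta<1$. Iteration yields, for an absolute $\alpha\in(0,1]$,
$$
\Omega(\rho)^2\le C\En_{4\rho}\le C(\rho/\rho_1)^{4\alpha}\En_{\rho_1/4}\le C\rho^{2\alpha}\|u\|_\infty^2.\qedhere
$$
\end{proof}

Our next aim is to replace $M$, near a given point, by a flat model. From now on $0<t\le n^{-\kappa}$ and
$$
r=\ell^{19/20}.
$$
Both $1/r$ and $r/\ell$ exceed a positive power of $n$.

\begin{lem}\label{loc}
There is a polynomial $\Pi$ of degree at most $r/h$, depending only on $n$ and $t$, such that $\|R-\Pi(D)\|$ is negligible for admissible sets. The entries $\Pi(D)_{xy}$ vanish for $d(x,y)>r/5$.
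\end{lem}

\begin{proof}
The spectrum of $1+tD$ lies in $[1,k]$ with $k=1+tn\log^4n\preceq(\ell/h)^2$. Chebyshev polynomials give an approximation of $1/y$ on $[1,k]$ of degree less than $m$ with error at most $2e^{-2m/\sqrt k}$. Take $m=\lfloor r/h\rfloor$. Then $m/\sqrt k\succeq r/\ell$. The last assertion holds because edges are shorter than $h/5$.
\end{proof}

Near $x\in M$ choose an isothermal coordinate $z=z_x$, with $z_x(x)=0$, in which the metric is $e^{2\gamma}|dz|^2$ and
\begin{equation}\label{iso}
\gamma(z)=\gamma_x(z)=-\tfrac14K(x)|z|^2+O(|z|^3).
\end{equation}
To obtain it, start with any isothermal coordinate centred at $x$. If the harmonic part of the $2$-jet of $\gamma$ is $\re Q(z)$, with $Q$ a holomorphic quadratic polynomial, pass to the coordinate $\int_0^ze^{Q}$. Starting from a finite atlas, we get coordinates that depend measurably on $x$, with uniform bounds on their domains and on the derivatives of $\gamma_x$.

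Let $\T=\mathbb R^2/(20r\mathbb Z)^2$. For a Borel function $H$ on $\T$ with $|H|\le1$, let $\E_H$ refer to the Poisson process of intensity $ne^H$ and to its Delaunay graph \emph{in the flat metric}. The operators $D,R$ and the inner product are defined as before, with the same factor $n$. This process also fails to be admissible with negligible probability. Put $H_x=2\gamma_x$ for $|z|\le5r$ and $H_x=0$ elsewhere.

\begin{lem}\label{couple}
The process on $M$ and the process on $\T$ of intensity $ne^{H_x}$ can be coupled so that they coincide in $|z|\le5r$ and, outside an event of probability $\preceq r^3$, every point in $|z|\le3r$ has the same neighbours in both graphs.
\end{lem}

\begin{proof}
The intensities agree in $|z|\le5r$, which gives the coupling. We may assume that both sets are admissible.

We first compare circles. Write $K=K(x)$. In $|z|\le5r$ we have $\nabla\gamma=O(r)$ and $\nabla^2\gamma=-\frac K2I+O(r)$. Geodesics there have Euclidean curvature at most $|\nabla\gamma|$. Let $|z_0|\le4r$ and $|w|\le2h$. The geodesic from $z_0$ to $z_0+w$ stays within $O(r|w|^2)$ of the straight segment and makes an angle $O(r|w|)$ with it. So their Riemannian lengths differ by $O(r^2|w|^3)$. Expanding the length of the segment, we find
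$$
d(z_0,z_0+w)=e^{\gamma(z_0)}|w|\Bigl(1+\tfrac12\nabla\gamma(z_0)\cdot w-\tfrac K{12}|w|^2+O(r|w|^2)\Bigr).
$$
Hence, for $\rho\le h$, the geodesic circle with centre $z_0$ and radius $e^{\gamma(z_0)}\rho(1-K\rho^2/12)$ satisfies
$$
|w|=\rho-\tfrac12\rho^2\,\nabla\gamma(z_0)\cdot w/|w|+O(r\rho^3).
$$
So does the Euclidean circle with radius $\rho$ and centre $c=z_0-\frac12\rho^2\nabla\gamma(z_0)$. Thus the geodesic disc lies between the Euclidean discs with centre $c$ and radii $\rho\pm\epsilon$, where $\epsilon=Crh^3$. By the contraction principle every $c$ with $|c|\le7r/2$ arises in this way.

Let $y$ be a point in $|z|\le3r$, and let $y'$ be its neighbour in at least one of the graphs. Let $\hat X$ be the periodic lift to $\mathbb R^2$ of the process on $\T$. For $c\in\mathbb R^2$ put
$$
\rho_0=\max(|y-c|,|y'-c|),\qquad \rho_1=\operatorname{dist}(c,\hat X\setminus\{y,y'\})\le h/10,
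$$
and let $m=\max_c(\rho_1^2-\rho_0^2)$. An empty Euclidean or geodesic disc has $y,y'$ on its boundary, so $m\ge-Ch\epsilon$.

Suppose that $m>h\epsilon$. Then $\rho_1-\rho_0>5\epsilon$ at a maximizer. So there are both a Euclidean and a geodesic disc containing $y,y'$ and no other point. Move the centre of such a disc along a geodesic towards the farther of the two points until it is equidistant from them. The ball about the new centre through $y,y'$ lies in the original disc. Hence $y\sim y'$ in both graphs.

A discrepancy therefore forces $|m|\le Crh^4$. Now $m$ is the value of a linear program in the four variables $c\in\mathbb R^2$ and $\beta_0,\beta_1\in\mathbb R$: maximize $\beta_1-\beta_0$ subject to
$$
|v|^2-2c\cdot v\le\beta_0\quad(v=y,y'),\qquad |v|^2-2c\cdot v\ge\beta_1\quad(v\in\hat X\setminus\{y,y'\}).
$$
The constraints are locally finite and the optimal set is compact and convex. At an extreme point of it at least four constraints are active. We obtain four distinct points $v_i$ of the process in $|z|\le4r$, within $h/2$ of $c$, for which the numbers $|v_i-c|^2$ differ by at most $|m|$. Consequently the determinant with rows $(1,v_i,|v_i|^2)$ is $O(rh^6)$.

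Let $S$ be the area of the triangle $v_1v_2v_3$, and $c_*,\rho_*$ its circumcentre and circumradius. The determinant equals $\pm2S(|v_4-c_*|^2-\rho_*^2)$. So $v_4$ is confined to a set of area $C\min(h^2,rh^6/S)$. By the Mecke formula, the expected number of such quadruples is at most
$$
Cn^4r^2\int_{|v_2-v_1|\le h}\int_{|v_3-v_1|\le h}\min\Bigl(h^2,\frac{rh^6}S\Bigr)dv_3\,dv_2
\le Cn^4r^3h^8\log n\preceq r^3.\qedhere
$$
\end{proof}

The following lemma is the main step. Its point is that derivatives with respect to the intensity are essentially no larger than the mean itself, however many points the torus contains.

\begin{lem}\label{smooth}
Let $\Phi$ be $\Tr(gR^2)$ or $\langle f-Rf,g\rangle$, where $f,g$ are Borel functions on $\T$ bounded by $n$. Suppose that $S\ge1/n$ and that $|\E_H\Phi|\le S$ whenever $|H|\le1$. Then for $|H_0|,|H_1|\le1/2$ there is a number $F'$ such that, for every $\varepsilon>0$ and $|\theta|\le1$,
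$$
|F'|\le C_\varepsilon n^\varepsilon S,\qquad
\bigl|\E_{H_0+\theta H_1}\Phi-\E_{H_0}\Phi-F'\theta\bigr|\le C_\varepsilon\bigl(n^\varepsilon S\theta^2+n^{-10}\bigr).
$$
\end{lem}

\begin{proof}
Divide $\T$ into equal squares $Q_i$ of side between $h$ and $2h$. The \emph{block} of $Q_i$ consists of $Q_i$ and the eight adjacent squares. Write $\E_\theta$ for $\E_{H_0+\theta H_1}$.

\emph{Step 1: products of local matrices.} Call a random symmetric matrix $Y$ of deterministic size \emph{local} if $Y=\sum_iY_i$, where $Y_i$ is symmetric, depends only on the points in the block of $Q_i$, and satisfies $-P_i\le Y_i\le P_i$ for deterministic matrices $P_i\ge0$ with $\sum_iP_i\le1$. In particular $\|Y\|\le1$. We claim that if each of $Y^1,\dots,Y^J$ is local or is a deterministic contraction, then
\begin{equation}\label{prod}
\bigl\|\partial_\theta^k\,\E_\theta(Y^1\cdots Y^J)\bigr\|\le C_k(J\log^2n)^k,\qquad k\ge0.
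\end{equation}

The sets $X_i=X\cap Q_i$ are independent. Let $\nu_i$ be the law of $X_i$ for $\theta=0$. Its law for general $\theta$ is $\xi_i^2\,d\nu_i$, where $\xi_i>0$ and
$$
2\log\xi_i=\theta\sum_{y\in X_i}H_1(y)-n\int_{Q_i}e^{H_0}(e^{\theta H_1}-1).
$$
Each $\theta$-derivative of the right side is $O(|X_i|+\log^2n)$. Poisson moment bounds give $\|\partial_\theta^k\xi_i\|_{L_2(\nu_i)}\le C_k\log^{2k}n$.

Let $U_i$ be the reflection of $L_2(\nu_i)$ in the line spanned by $1+\xi_i$. It is unitary and $U_i1=\xi_i$. Since $\|1+\xi_i\|^2\ge2$, we have $\|\partial_\theta^kU_i\|\le C_k\log^{2k}n$. Put $U=\bigotimes_iU_i$, acting on vector-valued functions in $L_2(\bigotimes_i\nu_i)$, and let random matrices act on this space by multiplication. For constant vectors $u,v$,
$$
\bigl(\E_\theta(Y^1\cdots Y^J)u,v\bigr)=\bigl((U^*Y^1U)\cdots(U^*Y^JU)u,v\bigr)_{L_2}.
$$

Deterministic matrices commute with $U$. For a local $Y$ write $Y_i=P_i^{1/2}W_iP_i^{1/2}$, where $\|W_i\|\le1$ and $W_i$ depends only on the block of $Q_i$. All but nine factors of $U$ cancel in $U^*W_iU$. Hence $\|\partial_\theta^k(U^*W_iU)\|\le C_k\log^{2k}n$. For any $\Psi,\Psi'$ in the space it follows that
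$$
\bigl|\bigl(\partial_\theta^k(U^*YU)\Psi,\Psi'\bigr)\bigr|
\le C_k\log^{2k}n\sum_i\|P_i^{1/2}\Psi\|\,\|P_i^{1/2}\Psi'\|
\le C_k\log^{2k}n\,\|\Psi\|\,\|\Psi'\|.
$$
Undifferentiated factors are contractions, so Leibniz's rule gives \eqref{prod}.

\emph{Step 2: the resolvent as a sum of such products.} Give each square $\lceil\log^4n\rceil$ slots. If it has no more points than slots, its points occupy the first slots in lexicographic order; the other slots are vacant. Our matrices are indexed by all the slots, so their size is deterministic and less than $n^2$.

Call a block good if none of its squares has more points than slots and every open disc of radius $h/10$ inside it contains a point. If the block of $Q_i$ is good, then the first slot $s_i$ of $Q_i$ is occupied. Moreover every empty disc with a point of $Q_i$ on its boundary has radius less than $h/10$, so the block determines the neighbours of these points. In this case define a quadratic form on functions of the slots by
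$$
\A_i(u)=\sum_{y\in X_i}\Bigl(u(y)^2+\frac{nt}2\sum_{y'\sim y}(u(y)-u(y'))^2\Bigr)
+(1+nt)\sum_{s\text{ vacant in }Q_i}(u(s)-u(s_i))^2 .
$$
Otherwise put $\A_i=0$. Define also the deterministic form
$$
\B_i(u)=\sum_{s\text{ in }Q_i}\Bigl(u(s)^2+(1+nt)\sum_{s'\text{ in the block of }Q_i}(u(s)-u(s'))^2\Bigr).
$$
We identify forms with symmetric matrices and put $\A=\sum\A_i$, $\B=\sum\B_i$. Then $0\le\A_i\le\B_i$ and $\B\ge1$. So $\B^{-1/2}$ is a contraction and
$$
Y=1-\B^{-1/2}\A\B^{-1/2}=\sum_i\B^{-1/2}(\B_i-\A_i)\B^{-1/2}
$$
is local, with $P_i=\B^{-1/2}\B_i\B^{-1/2}$.

Suppose that $X$ is admissible. Then all blocks are good. Each vacant slot is attached to a single occupied one, so the submatrix of $\A^{-1}$ on the occupied slots is $R$. Also $\B(u)\preceq\A(u)$. Indeed, a vacant slot of $Q_i$ can be replaced by $s_i$ at the cost of the last sum in $\A_i$, and differences between occupied slots are controlled by \eqref{P1}. Therefore $0\le Y\le1-(\log n)^{-C}$, and
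\begin{equation}\label{neumann}
\A^{-1}=\sum_{0\le j\le(\log n)^{C+2}}\B^{-1/2}Y^j\B^{-1/2}
\end{equation}
up to a negligible error.

For a function $f$ on $\T$ let $\hat f$ be the diagonal matrix with entry $f(y)$ at the slot occupied by $y$, and $0$ at unoccupied slots. It is $\sup|f|$ times a local matrix. Let $\mathbf e$ be the vector of ones. For admissible $X$,
$$
\Tr(gR^2)=\Tr(\hat g\A^{-1}\hat1\A^{-1}),\qquad
\langle f-Rf,g\rangle=n^{-1}\mathbf e^{T}(\hat g\hat f-\hat g\A^{-1}\hat f)\mathbf e .
$$

\emph{Step 3: interpolation.} Substitute the finite sum \eqref{neumann} into these expressions, for all configurations, and let $F(\theta)$ be the $\E_\theta$-mean of the result. Then $F(\theta)-\E_\theta\Phi$ is negligible, so $|F|\le2S$. By \eqref{prod}, $|F^{(k)}|\le C_kn^{5}$ for \emph{every} $k$. The Landau--Kolmogorov inequality on $[-1,1]$,
$$
\|F^{(j)}\|_\infty\le C_k\|F\|_\infty^{1-j/k}\bigl(\|F\|_\infty+\|F^{(k)}\|_\infty\bigr)^{j/k},
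$$
with $k$ large gives $\|F^{(j)}\|_\infty\le C_\varepsilon n^\varepsilon S$ for $j=1,2$. Taylor's formula, with $F'=F'(0)$, completes the proof.
\end{proof}

Fix a smooth radial function $\psi\ge0$ on $\mathbb R^2$, supported in the unit disc, with $\int\psi=1$.

\begin{proof}[Proof of Theorem \ref{trace}]
Put $\psi_x=\psi(z_x/r)$. Writing $d=d(x,y)$, we get from \eqref{iso} that $|z_x(y)|=d+K(y)d^3/12+O(d^4)$. Integration in geodesic polar coordinates about $y$ gives
$$
r^{-2}\int_M\psi_x(y)\,dx=1+c_1K(y)r^2+O(r^3),
$$
with $c_1$ depending only on $\psi$. Since $\Tr R^2\preceq\ell^{-2}$ by \eqref{P2},
\begin{equation}\label{part}
\E\Tr R^2=r^{-2}\int_M\bigl(1-c_1K(x)r^2\bigr)\,\E\Tr(\psi_xR^2)\,dx+O(n^\varepsilon r^3\ell^{-2}).
\end{equation}

On $\T$ put $F(H)=\E_H\Tr(\psi(z/r)R^2)$. By \eqref{P2}, this localized trace and its counterpart on $M$ are $\preceq(r/\ell)^2$ for all admissible sets. By Lemma \ref{loc}, up to a negligible error they depend only on the neighbours of the points in $|z|\le3r$. Lemma \ref{couple} therefore gives
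$$
\E\Tr(\psi_xR^2)=F(H_x)+O(n^\varepsilon r^5\ell^{-2}).
$$
Let $H_*=-|z|^2/(50r^2)$ for $|z|\le5r$ and $H_*=0$ elsewhere. Then $|H_*|\le1/2$, and by \eqref{iso} $H_x=25K(x)r^2H_*+O(r^3)$ uniformly. We apply Lemma \ref{smooth} twice, with $S\preceq(r/\ell)^2$. The first application, with $\theta$ of order $r^3$, removes the remainder. In the second, $H_0=0$, $H_1=H_*$ and $\theta=25K(x)r^2$. We obtain
$$
F(H_x)=F(0)+25F'K(x)r^2+O(n^\varepsilon r^5\ell^{-2}),
$$
where $F(0)$ and $F'$ depend only on $n,t$ and are $O(n^\varepsilon r^2\ell^{-2})$. Insert this in \eqref{part} and use $\int_MK=2\pi\chi$:
$$
\E\Tr R^2=r^{-2}F(0)\,V+2\pi\bigl(25F'-c_1F(0)\bigr)\chi+O(n^\varepsilon r^3\ell^{-2}).
$$
Here $r^3\ell^{-2}=\ell^{17/20}$, and $n^\varepsilon\le\ell^{-7/20}$ if $\varepsilon$ is small in terms of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Take $\kappa_0=\alpha^2/100$, $t=n^{-\kappa_0}$ and $\rho=t^{3/\alpha}\ge n^{-1/8}$. Then $\ell=\sqrt t$ and $r^3=t^{57/40}$. Let $\|f\|_{C^3}\le1$. For $x\in M$ put $g=\rho^{-2}\psi(z_x/\rho)$. We estimate the mean and the variance of $\langle f-Rf,g\rangle$.

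\emph{The mean.} Let $f_0=f-f(x)$ for $|z|\le r$ and $f_0=0$ elsewhere, so that $|f_0|\le Cr$. Since $R1=1$, Lemma \ref{loc} allows us to replace $f$ by $f_0$. Lemma \ref{couple} then transfers the mean to $\T$ with an error $\preceq r^3$. Since $H_x=O(r^2)$, Lemma \ref{smooth} with $S=Cr$ gives
$$
\E\langle f-Rf,g\rangle=\Lambda(f_0)+O(n^\varepsilon r^3),\qquad
\Lambda(w):=\E_{H=0}\langle w-Rw,g\rangle .
$$
The linear functional $\Lambda$ depends only on $n$, satisfies $|\Lambda(w)|\le2\sup|w|$, and is invariant under the symmetries of the square. Replace $f_0$ in $|z|\le r$ by its Taylor polynomial of degree two, with an error $O(r^3)$. By symmetry the monomials $z_1,z_2,z_1z_2$ contribute nothing, while $z_1^2$ and $z_2^2$ contribute equally. Define $\sigma_n$ by
$$
2t\sigma_n=-\Lambda\bigl(z_1^2\,1_{|z|\le r}\bigr).
$$
Then $t|\sigma_n|\le r^2$. Since $\Delta f(x)=-(\partial_1^2f+\partial_2^2f)(0)$,
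\begin{equation}\label{mean}
\E\langle f-Rf,g\rangle=t\sigma_n\Delta f(x)+O(t^{7/5}).
\end{equation}

\emph{The variance.} Let $\Phi(X)=\langle Rf,g\rangle$. Let $X$ be admissible, and let primes refer to $X'=X\cup\{z\}$. Put $v=R'g$ and $u=Rf$, and give $u$ at $z$ its value at a nearest point of $X$. Then
$$
\langle f,v\rangle=\langle u,v\rangle+t\En(u,v),\qquad
\langle u,g\rangle'=\langle u,v\rangle'+t\En'(u,v).
$$
Since $\Phi(X')=\langle f,v\rangle'$ and $\Phi(X)=\langle u,g\rangle$, subtraction gives
$$
\Phi(X')-\Phi(X)=t(\En-\En')(u,v)+O(n^{-1}\rho^{-2}).
$$
The two graphs differ in $\preceq1$ edges, all in $B(z,h)$. So
$$
|(\En-\En')(u,v)|\preceq\osc_{B(z,h)}u\cdot\osc_{B(z,h)}v .
$$
By \eqref{P1},
$$
n\int_M(\osc_{B(z,h)}u)^2dz\preceq\En(u)\le\|f\|^2/t\preceq1/t.
$$
We always have $\|v\|_\infty\le C\rho^{-2}$ and $\|D'v\|_\infty\le C\rho^{-2}/t$. On the event of Lemma \ref{holder} this gives $\osc_{B(z,h)}v\preceq n^{-\alpha/8}\rho^{-2}/t$ for all $z$. On its complement we use the bound for $\|v\|_\infty$. Now \eqref{var} yields
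$$
\Var\Phi\preceq\rho^{-4}\bigl(t^{-1}n^{-\alpha/4}+n^{-1/3}\bigr)\preceq\rho^{-4}t^{-1}n^{-\alpha/4}.
$$
The variances of $\langle f,g\rangle$ and $\langle1,g\rangle$ are $O(n^{-1}\rho^{-2})$, which is smaller.

Let $x$ run through a $\rho$-net of $O(\rho^{-2})$ points. By Chebyshev's inequality, all these variables are within $t^2$ of their means, except with probability
$$
\preceq\rho^{-6}t^{-5}n^{-\alpha/4}\le t^{-23/\alpha}t^{25/\alpha}\le t^2.
$$
In particular $\langle1,g\rangle=1+O(t^2)$. On the event of Lemma \ref{holder}, the oscillation of $f-Rf$ on any ball of radius $2\rho$ is $\preceq\rho^\alpha/t=t^2$. For $y\in X$ choose a net point $x$ within distance $\rho$. Then \eqref{mean} gives
$$
(f-Rf)(y)=t\sigma_n\Delta f(x)+O(t^{7/5})=t\sigma_n\Delta f(y)+O(t^{7/5}).
$$
Division by $t$ completes the proof.
\end{proof}

\end{document}
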